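\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Potential Jacquet--Langlands transfer]{A Potential Jacquet--Langlands Transfer for Reductive Groups via Twisted Fixed Points}
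\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Langlands' generalization of the Jacquet--Langlands correspondence predicts that automorphic representations of a reductive group $G$ transfer to its quasi-split inner form. We prove a potential form of this prediction for groups of every type, with no local hypothesis on the representation. Suppose that $G$ satisfies the Hasse principle and is quasi-split at the real places. Then $G$ becomes quasi-split over a cyclic extension of bounded degree to which its whole $L^2$-spectrum transfers. The transfer preserves the local components at all places that split in a second cyclic extension, and these may include any finite set of places where $G$ is quasi-split. The proof is a direct bijection between twisted and untwisted fixed points. It uses no endoscopy.
\end{abstract}

\maketitle

\section{Introduction}

Jacquet and Langlands (\cite{JL}) transferred automorphic representations from a quaternion algebra to $\GL(2)$ by comparing trace formulas. Shimizu (\cite{Sh}) realized this correspondence by theta series. Jiang, Liu, Xu and Zhang (\cite{JLXZ}) realized it for $\PGL(2)$ by a twisted automorphic descent, designed to reach orthogonal groups that are not quasi-split. Behind these works lies a general question, which is Langlands functoriality for the identity map of $L$-groups: is the automorphic spectrum of a reductive group contained in that of its quasi-split inner form?

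For inner forms of $\GL(n)$ the answer is given in \cite{B,BR}, and for classical groups the question belongs to the endoscopic classification (\cite{A13}). For a general group, the published results that we know impose local conditions, such as a Steinberg component, which simplify the trace formula; see \cite{KS,RoW}, and \cite{La} for cyclic base change. The stabilized trace formula (\cite{MW}; see \cite{HD} for the weighted fundamental lemma) does not by itself remove these conditions, since its endoscopic terms may cancel.

The objective of this paper is to give a potential answer without any condition on the representation. We pass to a cyclic extension $K/F$ over which the group becomes quasi-split. Following Saito, Shintani and Langlands (\cite{L80,AC}), we then compare a twisted trace over $K$ with a trace over $F$. Endoscopy enters such a comparison through a cohomological obstruction to the existence of rational twisted conjugacy classes. The main idea is that this obstruction has bounded order, and that it is divisible by $n$ when the character defining $K$ is divisible by $n$. For suitable $K$ it therefore vanishes for all classes at once.

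\subsection{The $L^2$-spectrum}
Let $G$ be a connected reductive group over a number field $F$, with ring of adeles $\BA$. Let $\Spec(G)$ be the set of irreducible summands of the unitarily induced representations $\Ind_{P(\BA)}^{G(\BA)}\varrho$. Here $P$ is a parabolic $F$-subgroup, possibly $G$, and $\varrho$ is an irreducible unitary discrete automorphic representation of its Levi quotient. These are the representations that make up $L^2(G(F)\bs G(\BA))$ (\cite{L76}). They include all unitary cuspidal and residual representations.

We assume the Hasse principle:
\begin{equation}\tag{H}
H^1(L,G)\longrightarrow\prod_w H^1(L_w,G)\ \text{ has trivial kernel for every finite extension } L/F.
\end{equation}
It holds for simply connected groups and adjoint groups (\cite[Theorems 6.6 and 6.22]{PR}), and for all inner forms of split reductive groups (\cite[\S4]{K84}).

\subsection{Roots of a cyclic extension}\label{ss:root}
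Let $r$ be the absolute rank of $G$, and let $N_0$ be the least common multiple of the orders of the finite subgroups of $\GL_r(\BZ)$. Let $N_1$ be the least common multiple of the numbers $|\pi_0(Z(C_M(s)))|$, where $M$ is a Levi subgroup of $G_{\bar F}$ and $C_M(s)$ is the centralizer of a semisimple element $s\in M$. Up to conjugacy there are finitely many such centralizers. Put
$$
N=N_0N_1,\qquad n=N^2 .
$$
These integers depend only on the absolute root datum of $G$.

Put $\Gamma=\Gal(\bar F/F)$. Let $K\subset\bar F$ be a cyclic extension of $F$ of degree $\ell$, with generator $\theta$. A \emph{root} of $K/F$ is a continuous homomorphism
$$
\nu:\Gamma\longrightarrow\BZ/n\ell\BZ,\qquad \sigma|_K=\theta^{\nu(\sigma)},
$$
which is trivial on all complex conjugations. Let $K'\supset K$ be the cyclic extension of $F$ cut out by $\nu$. Let $\Sigma$ be the set of places of $F$ that split completely in $K'$. It contains the archimedean places.

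\subsection{The potential transfer}
Let $G^*$ be the quasi-split inner form of $G$. Our main result is the following.

\begin{thm}\label{JLthm}
Assume that $G$ satisfies {\rm (H)} and is quasi-split at every real place. Let $\Sigma_0$ be a finite set of places at which $G$ is quasi-split. There are cyclic extensions $K\subset K'$ of $F$ with the following properties.
\begin{enumerate}
\item The degree $[K':F]$ is bounded in terms of the absolute root datum of $G$. The archimedean places and the places in $\Sigma_0$ split completely in $K'$.
\item The group $G_K$ is isomorphic to $G^*_K$.
\item For every $\pi\in\Spec(G)$ there is $\Pi\in\Spec(G^*_K)$ such that $\Pi_w\cong\pi_v$ for every place $v$ that splits completely in $K'$ and every place $w\mid v$ of $K$.
\end{enumerate}
\end{thm}

The fields do not depend on $\pi$. Part (3) includes the archimedean places and the split places where $\pi$ is ramified. The theorem is deduced from a base change theorem, in which there is no restriction on the degree $\ell$.

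\begin{thm}\label{BCthm}
Assume that $G$ satisfies {\rm (H)}, and let $K/F$ be a cyclic extension with a root $\nu$. For every $\pi\in\Spec(G)$ there is $\Pi\in\Spec(G_K)$ such that $\Pi_w\cong\pi_v$ for all $v\in\Sigma$ and all $w\mid v$.
\end{thm}

The generalized Ramanujan problem asks which local representations occur in $\Spec(G)$ (see \cite{BS,C}). Taking $\Sigma_0=\{v\}$ in Theorem \ref{JLthm} shows that any bound proved for $G^*$ over all number fields holds for $G$, without loss, at every place where $G$ is quasi-split.

\begin{cor}\label{Ram}
Let $G$ be as in Theorem \ref{JLthm}, and let $v$ be a place at which $G$ is quasi-split. There is a cyclic extension $K/F$ of bounded degree, split at $v$, such that every local component at $v$ of a member of $\Spec(G)$ is a local component of a member of $\Spec(G^*_K)$.
\end{cor}

One can also reach any solvable extension that is split at infinity. Let $F^{\rm cyc}$ be the cyclotomic $\hat\BZ$-extension of $F$.

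\begin{cor}\label{solv}
Assume that $G$ satisfies {\rm (H)}. Let $L/F$ be a finite solvable Galois extension in which the archimedean places split. There are a finite layer $F_1$ of $F^{\rm cyc}/F$ and a finite extension $L'/LF_1$, split over $F$ at the archimedean places, with the following property. For every $\pi\in\Spec(G)$ there is $\Pi\in\Spec(G_{LF_1})$ with $\Pi_w\cong\pi_v$ whenever $v$ splits completely in $L'$ and $w\mid v$.
\end{cor}

These results fall short of Langlands' conjecture itself. We extend the base field, we control only the split places, and Theorem \ref{JLthm} excludes groups that are not quasi-split at a real place. We return to this in Section 5.

In Section 2 we match twisted conjugacy classes over $K$ with conjugacy classes over $F$. The local arguments there are not new. At unramified places we use Kottwitz's bijection for unit elements (\cite{K86}), and at the other non-split places we use descent to a neighbourhood of the identity, as in \cite{AC,La}. The new step is the global Lemma \ref{key}. In Section 3 we show that the matching respects a truncation modelled on Arthur's (\cite{A78}), and obtain an exact identity of truncated traces. In Section 4 we apply this identity to high convolution powers of one test function. This gives a weak containment of representations, from which the theorems follow.

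\section{On Twisted Classes and Their Matching}

Fix $K$, $\theta$ and $\nu$ as in \S\ref{ss:root}. Fix embeddings $\bar F\subset\bar F_v$, and let $\Gamma_v\subset\Gamma$ be the decomposition groups. All cochains are locally constant. Let $k_\sigma\in\{0,\dots,n\ell-1\}$ represent $\nu(\sigma)$, and define an integral $2$-cocycle $\beta$ by
$$
k_\sigma+k_\tau-k_{\sigma\tau}=n\ell\,\beta(\sigma,\tau).
$$
For $v\in\Sigma$, both $k$ and $\beta$ vanish on $\Gamma_v$.

\subsection{Twisted classes and pairs}
We treat two cyclic algebras at once. Put $K_0=F^\ell$ and $K_1=K$, and put $H_i=\mathrm{Res}_{K_i/F}G$ for $i=0,1$. Let $E$ be $F$ or some $F_v$. We identify $H_i(\bar E)$ with the group of $\ell$-periodic functions $y:\BZ\to G(\bar E)$. Then $(\theta y)(j)=y(j+1)$, and $H_i(E)$ is defined by
$$
y(j+ik_\sigma)=\sigma(y(j)),\qquad\sigma\in\Gal(\bar E/E).
$$
In particular $H_0(F_v)=H_1(F_v)=G(F_v)^\ell$ for $v\in\Sigma$. A \emph{twisted class} is an orbit for $\delta\mapsto y^{-1}\delta\,\theta(y)$.

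An \emph{$i$-pair} over $E$ consists of $\gamma\in G(\bar E)$ and a cochain $z:\Gal(\bar E/E)\to G(\bar E)$ with
\begin{equation}\label{pair}
z_\sigma\,\sigma(\gamma)\,z_\sigma^{-1}=\gamma,\qquad
z_\sigma\,\sigma(z_\tau)=\gamma^{\,in\beta(\sigma,\tau)}z_{\sigma\tau}.
\end{equation}
It is \emph{equivalent} to $(g^{-1}\gamma g,\ g^{-1}z_\sigma\sigma(g))$ for every $g\in G(\bar E)$.

The functions $c:\BZ\to G(\bar E)$ with $c(j+\ell)=\gamma c(j)$ form a right torsor under $H_i(\bar E)$. By \eqref{pair}, the rule $(\sigma c)(j)=z_\sigma\sigma(c(j-ik_\sigma))$ is a Galois action on this set. We obtain an $H_i$-torsor $X_i(\gamma,z)$ over $E$, whose $E$-points are the $c$ with
\begin{equation}\label{points}
c(j+\ell)=\gamma\,c(j),\qquad c(j+ik_\sigma)=z_\sigma\,\sigma(c(j)).
\end{equation}
For such a $c$, define $\delta_c\in H_i(E)$ by $\delta_c(j)=c(j)^{-1}c(j+1)$. Then $\delta_{cy}=y^{-1}\delta_c\theta(y)$.

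\begin{lem}\label{dict}
The map $c\mapsto\delta_c$ induces a bijection from the equivalence classes of $i$-pairs with $X_i(\gamma,z)(E)\neq\emptyset$ to the twisted classes in $H_i(E)$. The relation $cy=gc$ identifies the twisted centralizer of $\delta_c$ in $H_i(E)$ with the stabilizer of $(\gamma,z)$ in $G(\bar E)$.
\end{lem}

\begin{proof}
For $\delta\in H_i(E)$, the recursion $c(j+1)=c(j)\delta(j)$ has a solution, unique up to left multiplication by a constant. The functions $c(j+\ell)$ and $\sigma(c(j-ik_\sigma))$ are also solutions. This defines $\gamma$ and $z$ satisfying \eqref{points}, and \eqref{pair} follows from \eqref{points}. Changing the solution replaces the pair by an equivalent one. Both assertions follow, since $H_i(E)$ acts simply transitively on $X_i(\gamma,z)(E)$.
\end{proof}

For $i=0$ the classes in the lemma are those of the pairs $(\gamma,1)$ with $\gamma\in G(E)$.

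\subsection{Calculation at the non-split places}\label{ss:local}
Fix an embedding $G\subset\GL_m$, which gives an integral model of $G$. Fix also an $F$-basis of the Lie algebra $\fg$. Let $\|\cdot\|_v$ be the corresponding maximum norm on $\bigwedge\fg\otimes\bar F_v$, formed with the extension of the normalized absolute value of $F_v$. The group $G$ acts on $\bigwedge\fg$ through the adjoint action. We call an element \emph{isometric} if it preserves $\|\cdot\|_v$.

Let $S$ be a finite set of places, disjoint from $\Sigma$. We take it so large that for $v\notin\Sigma\cup S$ the following hold: $v\nmid n\ell$, the extension $K'/F$ is unramified at $v$, the model of $G$ is smooth with connected fibres at $v$, and its integral points are isometric. Let $v\notin\Sigma$ have residue characteristic $p$. We define subgroups $U_v\subset G(F_v)$ and $U_{1,v}\subset H_1(F_v)$, a set $\Omega_{1,v}\subset H_1(F_v)$, a class of \emph{small} elements $\gamma\in G(\bar F_v)$, and cochains $\zeta_v=\zeta_v^\gamma$ on $\Gamma_v$.

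\smallskip
\emph{The case $v\notin S$.} Put $U_v=G(\CO_v)$ and $U_{1,v}=\Omega_{1,v}=H_1(\CO_v)$. Call $\gamma$ small if it is conjugate in $G(\bar F_v)$ to an integral element. Choose $a\in\hat\BZ$ with zero $p$-component and $a\equiv\nu(\mathrm{Frob}_v)\bmod n\ell$. With $\deg:\Gamma_v\to\hat\BZ$ the unramified quotient, put
$$
\zeta_v(\sigma)=\gamma^{\,e(\sigma)},\qquad e(\sigma)=\frac{k_\sigma-a\deg\sigma}{n\ell}\in\hat\BZ .
$$
The closure of $\gamma^{\BZ}$ is the product of a finite group and a pro-$p$ group, and the $p$-component of $e(\sigma)$ is $k_\sigma/n\ell$. Hence $\zeta_v$ is locally constant.

\smallskip
\emph{The case $v\in S$.} Let $\Lambda$ be the product of a fixed lattice in $\fg(F_v)$ and a large power of $p$. Put
$$
U_v=\exp\Lambda,\qquad U_{1,v}=\exp(\Lambda\otimes_{\CO_v}\CO_{K\otimes F_v}).
$$
These are groups of isometric elements, and $U_{1,v}^\theta=U_v$. Call $\gamma$ small if it is conjugate in $G(\bar F_v)$ to an element of $U_v$. Then $\gamma^t=\exp(t\log\gamma)$ is defined for $t\in(n\ell)^{-1}\BZ_p$, and it is isometric when $\gamma\in U_v$. Put
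$$
\zeta_v(\sigma)=\gamma^{\,k_\sigma/n\ell},\qquad
\Omega_{1,v}=\{u^{-1}\gamma^{1/\ell}\theta(u)\ :\ u\in U_{1,v},\ \gamma\in U_v\}.
$$
The set $\Omega_{1,v}$ is compact. It is also open: since $\mathrm{Lie}\,H_1=\fg\oplus(\theta-1)\mathrm{Lie}\,H_1$, the map $(u,\epsilon)\mapsto u^{-1}\epsilon\,\theta(u)$ from $H_1(F_v)\times G(F_v)$ is a submersion for $\epsilon$ near $1$.

\smallskip
In both cases put $U_{0,v}=\Omega_{0,v}=U_v^\ell$. The set $\Omega_{i,v}$ is stable under twisted conjugation by $U_{i,v}$. For $v\in\Sigma$, call every element small and put $\zeta_v=1$. At every place we then have
\begin{equation}\label{dzeta}
\zeta_v(\sigma)\zeta_v(\tau)\zeta_v(\sigma\tau)^{-1}=\gamma^{\beta(\sigma,\tau)} .
\end{equation}
The map $\gamma\mapsto\zeta_v^\gamma(\sigma)$ commutes with conjugation and with the Galois action. Moreover $\zeta_v(\sigma)$ lies in the Zariski closure of $\gamma^\BZ$. For $v\notin S$ this follows by continuity. For $v\in S$ it holds because a convergent power series in $t$ that vanishes on $\BZ$ is zero. By \eqref{dzeta},
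\begin{equation}\label{loctwist}
(\gamma,z)\longmapsto(\gamma,\zeta_v^nz)
\end{equation}
is a bijection from the $0$-pairs to the $1$-pairs over $F_v$ with $\gamma$ small, and it respects equivalence.

\begin{lem}\label{local}
Let $v\notin\Sigma$ and $i\in\{0,1\}$.
\begin{enumerate}
\item Every element of $\Omega_{i,v}$ has the form $\delta_c$ with $c\in X_i(\gamma,\zeta_v^{in})(F_v)$ and $\gamma\in U_v$.
\item Let $\gamma\in G(F_v)$ be small. There is a bijection
$$
\{c\in X_i(\gamma,\zeta_v^{in})(F_v):\delta_c\in\Omega_{i,v}\}/U_{i,v}\ \longrightarrow\
\{x\in G(F_v):x^{-1}\gamma x\in U_v\}/U_v ,
$$
equivariant for the centralizer of $\gamma$ in $G(F_v)$. If $c$ corresponds to $x$, then $x^{-1}c(j)$ is isometric for all $j$. For $v\notin S$, the element $c$ corresponds to $x$ exactly when all $x^{-1}c(j)$ are integral.
\end{enumerate}
In particular, \eqref{loctwist} carries the twisted classes that meet $\Omega_{0,v}$ onto those that meet $\Omega_{1,v}$.
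\end{lem}

\begin{proof}
For $i=0$, take $c(0)=1$ in (1) and $x=c(0)$ in (2). Let $i=1$.

Suppose first that $v\notin S$. By Lang's theorem and Hensel's lemma, unramified cocycles with values in $G(\CO_v^\ur)$ or $H_1(\CO_v^\ur)$ are coboundaries.

For (1), solve $\delta_c=\delta$ with $c(0)=1$. The resulting pair $(\gamma,z)$ is unramified and has values in $G(\CO_v^\ur)$. The cocycle $\zeta_v^{-n}z$ becomes trivial when $c$ is multiplied on the left by a suitable element of $G(\CO_v^\ur)$. Then $\gamma$ is Galois invariant, so it lies in $U_v$.

For (2), note that $k_\sigma=0$ and $\zeta_v(\sigma)=1$ on inertia, so $c$ has values in $G(F_v^\ur)$. If $\delta_c$ is integral, the coset $c(j)G(\CO_v^\ur)$ does not depend on $j$. By \eqref{points} it is fixed by $\gamma$, hence by the closure of $\gamma^\BZ$, and hence by $\Gamma_v$. So it equals $xG(\CO_v^\ur)$ for a unique $x\in G(F_v)/U_v$, and $x^{-1}\gamma x\in U_v$. Conversely, let such an $x$ be given. The points of $X_1(\gamma,\zeta_v^n)$ with values in $xG(\CO_v^\ur)$ form a Galois stable torsor under $H_1(\CO_v^\ur)$. Its fixed points form exactly one $U_{1,v}$-orbit.

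Suppose now that $v\in S$. The function $c_*(j)=\gamma^{j/\ell}$ is an $F_v$-point of $X_1(\gamma,\zeta_v^n)$, and $\delta_{c_*}=\gamma^{1/\ell}$. This proves (1).

A point $c$ satisfies $\delta_c\in\Omega_{1,v}$ exactly when $c=c_*xu$ with $u\in U_{1,v}$, $x\in H_1(F_v)$ and
$$
x^{-1}\gamma^{1/\ell}\theta(x)=\gamma_1^{1/\ell}\quad\text{for some }\gamma_1\in U_v .
$$
Multiplying the $\ell$ translates of this equation under $\theta$ gives $x^{-1}\gamma x=\gamma_1$. Hence $x^{-1}\gamma^{1/\ell}x=\gamma_1^{1/\ell}$, and so $\theta(x)=x$. Thus the condition on $x$ says that $x\in G(F_v)$ and $x^{-1}\gamma x\in U_v$. The element $x$ is unique modulo $U_{1,v}^\theta=U_v$, and $x^{-1}c(j)=\gamma_1^{j/\ell}u(j)$ is isometric. Equivariance is clear in both cases.
\end{proof}

\subsection{Vanishing of the global obstruction}
For $\gamma\in G(\bar F)$ with Jordan decomposition $\gamma_s\gamma_u$, put
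$$
D=D_\gamma=Z(C_G(\gamma_s))\times\overline{\gamma_u^{\BZ}},
$$
where the bar denotes Zariski closure. This commutative group contains $\gamma$ and is central in $C_G(\gamma)$. It lies in every parabolic subgroup $P$ containing $\gamma$. Indeed, $P$ contains $\gamma_u$ and a maximal torus through $\gamma_s$, and this torus contains $Z(C_G(\gamma_s))$.

Suppose that the conjugacy class of $\gamma$ is $\Gamma$-stable. Choose $g_\sigma$ with $g_\sigma\sigma(\gamma)g_\sigma^{-1}=\gamma$, and put ${}^\sigma t=g_\sigma\sigma(t)g_\sigma^{-1}$ for $t\in D$. This action does not depend on the choice of $g_\sigma$. It makes $D$ an $F$-group, and $\gamma\in D(F)$.

\begin{lem}\label{key}
Suppose in addition that $\gamma$ is small at every place. There are a cochain $\omega:\Gamma\to D(\bar F)$ and elements $t_v\in D(\bar F_v)$, integral for almost all $v$, such that
$$
\omega_\sigma\,{}^\sigma\omega_\tau\,\omega_{\sigma\tau}^{-1}=\gamma^{\,n\beta(\sigma,\tau)}\quad(\sigma,\tau\in\Gamma),\qquad
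\omega_\sigma=t_v\,\zeta_v(\sigma)^n\,{}^\sigma t_v^{-1}\quad(\sigma\in\Gamma_v).
$$
\end{lem}

\begin{proof}
We first show that $N$ kills each group $H^1(F_v,D)$ and each everywhere locally trivial class in $H^2(F,D)$. The $N_1$-th power map sends $D$ into $D^0$. The group $D^0$ is the product of a vector group and a torus of dimension at most $r$. The torus splits over a Galois extension of degree dividing $N_0$. Over that extension its $H^1$ vanishes by Hilbert's Theorem 90, and its locally trivial $H^2$ vanishes by the Hasse principle for the Brauer group. Restriction and corestriction give the claim.

The cochain $\zeta_v$ has values in $D(F_v)$. By \eqref{dzeta}, the class of $\gamma^\beta$ in $H^2(F,D)$ is therefore everywhere locally trivial. So $\gamma^{N\beta}$ is the coboundary of a cochain $\omega'$. For each $v$, the cochain $\omega'\zeta_v^{-N}$ is a cocycle on $\Gamma_v$, and its $N$-th power is a coboundary. Since $n=N^2$, the cochain $\omega=(\omega')^N$ has both required properties.

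For almost all $v$, the cocycle $\omega\zeta_v^{-n}$ is unramified with values in $D^0(\CO_v^\ur)$. Lang's theorem then provides an integral $t_v$.
\end{proof}

Fix one such $\omega$ for each geometric conjugacy class, and transport it to the other elements of the class by conjugation. This is unambiguous because $D$ is central in $C_G(\gamma)$. Call a twisted class in $H_i(F)$ \emph{relevant} if, for every $v\notin\Sigma$, the twisted class that it generates in $H_i(F_v)$ meets $\Omega_{i,v}$.

\begin{prop}\label{classes}
The map $(\gamma,z)\mapsto(\gamma,\omega z)$ induces a bijection from the relevant twisted classes in $H_0(F)$ to the relevant twisted classes in $H_1(F)$.
\end{prop}

\begin{proof}
By Lemma \ref{local}(1), the element $\gamma$ attached to a relevant class is small at every place. For such $\gamma$, the map is a bijection from $0$-pairs to $1$-pairs over $F$, and it respects equivalence. Over $F_v$, the element $t_v$ makes $(\gamma,\omega z)$ equivalent to $(\gamma,\zeta_v^nz)$.

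For $v\in\Sigma$ the torsors $X_0(\gamma,z)$ and $X_1(\gamma,\omega z)$ are therefore isomorphic over $F_v$. For $v\notin\Sigma$, by Lemma \ref{local}, the first has an $F_v$-point $c$ with $\delta_c\in\Omega_{0,v}$ if and only if the second has one with $\delta_c\in\Omega_{1,v}$. By (H) and Shapiro's lemma, an $H_i$-torsor with points over every $F_v$ has an $F$-point. Lemma \ref{dict} completes the proof.
\end{proof}

\section{Certain Truncated Traces}

For a reductive $F$-group $H$, let $A_H$ be the identity component of the group of real points of the maximal $\BQ$-split central torus of $\mathrm{Res}_{F/\BQ}H$. Put $[H]=H(F)A_H\bs H(\BA)$. A function $\phi\in C_c^\infty(H(\BA))$ acts on $L^2([H])$ by the operator $R(\phi)$ with kernel
$$
\mathcal K_\phi(x,y)=\sum_{\delta\in H(F)}\int_{A_H}\phi(ax^{-1}\delta y)\,da .
$$

\subsection{Degrees of parabolic subgroups}
Let $H=H_i$. A parabolic $F$-subgroup $\bP$ of $H$ is given by a periodic sequence of parabolic subgroups $\bP(j)$ of $G_{\bar F}$. Choose $\mathbf e\in\bigwedge\fg\otimes K_i$ such that $\mathbf e(j)$ spans the top exterior power of the Lie algebra of the unipotent radical of $\bP(j)$. For $y\in H(\BA)$ put
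$$
\deg_\bP(y)=-\sum_v\sum_{j=0}^{\ell-1}\log\|y_v(j)^{-1}\mathbf e(j)\|_v .
$$
By the product formula this does not depend on $\mathbf e$. Using operator norms on $\bigwedge\fg$, put
$$
|g|=\sum_v\sum_{j=0}^{\ell-1}\log\max\big(\|g_v(j)\|_v,\|g_v(j)^{-1}\|_v\big).
$$
This function is subadditive, invariant under the center, and bounded on compact sets. For $\xi\in H(F)$ we have
\begin{equation}\label{degprop}
\deg_{\xi\bP\xi^{-1}}(\xi y)=\deg_{\theta\bP}(\theta y)=\deg_\bP(y),\qquad
|\deg_\bP(yg)-\deg_\bP(y)|\le|g| .
\end{equation}
Let $m_\bP$ be the sum of the heights of the absolute roots in the unipotent radical of $\bP$. Put
$$
h(y)=\sup_\bP\ \deg_\bP(y)/m_\bP ,
$$
where $\bP$ runs over the proper parabolic $F$-subgroups that are $H(F)$-conjugate to $\theta\bP$. The supremum of the empty set is $-\infty$. Then $h$ is a $\theta$-invariant function on $[H]$. For $\delta\in H(F)$, let $h_\delta(y)\le h(y)$ be the same supremum, taken only over the $\bP$ with $\delta\,\theta(\bP)\,\delta^{-1}=\bP$.

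\begin{lem}\label{red}
There is a constant $C_0$ with the following property. Let $y\in H(\BA)$, $\delta\in H(F)$ and $g=y^{-1}\delta\,\theta(y)$. If $T\ge C_0(1+|g|)$, then $h(y)\le T$ if and only if $h_\delta(y)\le T$.
\end{lem}

\begin{proof}
Fix a minimal parabolic subgroup $\bP_0$, with simple relative roots $\Delta$. Let $Y:H(\BA)\to\fa_0$ be the Iwasawa map, taken modulo the center. By \eqref{degprop} we may move $y$ into a Siegel set, so that $\alpha(Y)\ge-O(1)$ for $\alpha\in\Delta$, where $Y=Y(y)$. For a standard parabolic subgroup $\bQ$, let $\Delta_\bQ$ be the set of simple roots outside its Levi factor. We have $\deg_\bQ(y)=2\rho_\bQ(Y)+O(1)$.

We use the following inequality of reduction theory (\cite{A78}, \cite[Chapter 3]{LW}). If $\lambda$ is dominant and $\xi\in H(F)$ lies in the Bruhat cell of the Weyl element $s$, then $\lambda(Y(\xi y))\le\lambda(sY)+O(1)$.

Suppose that $s$ is not in the Weyl group of the Levi factor of $\bQ$. Then $2\rho_\bQ-2s^{-1}\rho_\bQ$ is a sum of simple roots which is not orthogonal to $\rho_\bQ$, so it involves some $\alpha\in\Delta_\bQ$. Hence every conjugate $\bQ'\neq\bQ$ of $\bQ$ satisfies
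\begin{equation}\label{gap}
\deg_{\bQ'}(y)\le\deg_\bQ(y)-\min_{\alpha\in\Delta_\bQ}\alpha(Y)+O(1).
\end{equation}
In particular, the supremum of the degrees of the conjugates of $\bQ$ is $2\rho_\bQ(Y)+O(1)$.

Write $O_g$ for a quantity bounded by a constant times $1+|g|$. The automorphism $\theta$ permutes the conjugacy classes of parabolic subgroups, and so it acts on $\Delta$ and on $\fa_0$. Since $\theta(y)=\delta^{-1}yg$, it follows from \eqref{degprop} that the suprema attached to a class and to its image under $\theta$ differ by at most $|g|$. Thus $\theta Y=Y+O_g$.

Let $\rho^\vee\in\fa_0$ be the projection of half the sum of the positive absolute coroots. It is fixed by $\theta$. It satisfies $2\rho_\bQ(\rho^\vee)=m_\bQ$, and $\alpha(\rho^\vee)\ge1$ for $\alpha\in\Delta$. Suppose that $h=h(y)>T$, and write
$$
Y-h\rho^\vee=\sum_{\alpha\in\Delta}b_\alpha\alpha^\vee .
$$
Then $b_{\theta\alpha}=b_\alpha+O_g$. The number $\rho_\bQ(\alpha^\vee)$ is positive for $\alpha\in\Delta_\bQ$ and zero otherwise. Apply the inequality $\deg_\bQ(y)\le m_\bQ h$ to those $\bQ$ for which $\Delta_\bQ$ is a single $\theta$-orbit. This gives $b_\alpha\le O_g$ for all $\alpha$.

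Now choose $\bP$ in the definition of $h(y)$ with $\deg_\bP(y)/m_\bP>\max(T,h-1)$. Let $\bQ$ be its standard conjugate. Then $2\rho_\bQ(Y)\ge m_\bQ h-O(1)$, so $b_\alpha=O_g$ for $\alpha\in\Delta_\bQ$. Distinct simple roots pair non-positively, so $\alpha(Y)\ge h-O_g$ for $\alpha\in\Delta_\bQ$.

By \eqref{gap}, every conjugate of $\bQ$ other than $\bQ$ has degree at most $m_\bQ h-h+O_g$. By \eqref{degprop}, both $\bP$ and $\delta\,\theta(\bP)\,\delta^{-1}$ have degree at least $m_\bQ h-O_g$. If $C_0$ is large, both are equal to $\bQ$. Hence $h_\delta(y)>T$. The other implication is trivial.
\end{proof}

The proof also shows that $h<\infty$. Taking $\bP=\bP_0$, we see that $h(y)\le T$ implies $Y(y)=O(1+T)$ on the Siegel set. So $\{h\le T\}$ lies in one of Arthur's truncated domains, with parameter $O(1+T)$. Over such a domain, the integral of $|\mathcal K_\phi(y,y)|$ is bounded by a polynomial in the parameter (\cite[Theorem 3.1]{FL}, the case $P=G$). Let $1_T$ denote multiplication by the characteristic function of $\{h\le T\}$. For fixed $\psi\in C_c^\infty(H(\BA))$ and $T\ge0$ we obtain
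\begin{equation}\label{HS}
\|1_TR(\psi)\|_{\rm HS}^2=\int_{h\le T}\mathcal K_{\psi*\psi^*}(y,y)\,dy\le C_\psi(1+T)^{C_1}.
\end{equation}

\subsection{The identity of truncated traces}
Write $\BA=\BA_\Sigma\times\BA^\Sigma$, and fix a Haar measure on $G(\BA_\Sigma)$. Put $U_i=\prod_{v\notin\Sigma}U_{i,v}$ and $\Omega_i=\prod_{v\notin\Sigma}\Omega_{i,v}$. Give $H_i(\BA)=G(\BA_\Sigma)^\ell\times H_i(\BA^\Sigma)$ the product measure for which $U_i$ has volume one. For $\Phi\in C_c^\infty(G(\BA_\Sigma)^\ell)$ put $\phi_i=\Phi\otimes1_{\Omega_i}$ and
$$
J_i^T(\Phi)=\int_{\{y\in[H_i]\,:\,h(y)\le T\}}\mathcal K_{\phi_i}(y,\theta y)\,dy .
$$

\begin{prop}\label{identity}
There are constants $\kappa,C_0>0$ such that
$$
J_1^T(\Phi)=\kappa\,J_0^T(\Phi)\qquad\text{whenever}\quad T\ge C_0\Big(1+\sup_{g\in\operatorname{supp}\Phi}|g|\Big).
$$
\end{prop}

\begin{proof}
We have $A_{H_i}=A_G\times(1-\theta)A_{H_i}$. Put $\phi_i^\natural(g)=\int_{A_G}\phi_i(ag)\,da$. The elements of $\Omega_i$ are isometric, so Lemma \ref{red} applies on the support of $\phi_i^\natural$. Up to a positive constant, $J_i^T(\Phi)$ is therefore equal to
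$$
\int_{H_i(F)A_G\bs H_i(\BA)}\ \sum_{\delta\in H_i(F)}\phi_i^\natural(y^{-1}\delta\,\theta y)\,1[h_\delta(y)\le T]\,dy .
$$
This converges absolutely, because $\{h\le T\}$ is relatively compact in $[H_i]$. Only relevant twisted classes contribute. We show that two classes matched by Proposition \ref{classes} contribute equally.

The two classes are given by pairs $(\gamma,1)$ and $(\gamma,\omega)$ with $\gamma\in G(F)$. Write $X_0$ and $X_1$ for their torsors, choose $c_i\in X_i(F)$, and put $\delta_i=\delta_{c_i}$. Both pairs have stabilizer $C(F)$, where $C=C_G(\gamma)$, since $\omega$ is central in $C$. Identify $H_i(\BA)$ with $X_i(\BA)$ by $y\mapsto c=c_iy$. By Lemma \ref{dict}, the two contributions are
\begin{equation}\label{unfold}
\int_{C(F)A_G\bs X_i(\BA)}\phi_i^\natural(\delta_c)\,1[h_{\delta_i}(y)\le T]\,dc .
\end{equation}
The integrand is right $U_i$-invariant. It is supported on the set $X_i^+$ of those $c$ with $\delta_{c,v}\in\Omega_{i,v}$ for all $v\notin\Sigma$.

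\smallskip
\emph{The domains.} By Lemma \ref{key}, left multiplication by $t_v$ maps $X_1(\gamma,\zeta_v^n)(F_v)$ onto $X_1(F_v)$. It does not change $\delta_c$. For $v\in\Sigma$ its source is $X_0(F_v)$. For $v\notin\Sigma$ we compose it with the bijections of Lemma \ref{local}(2). For almost all $v$ the elements $c_0$, $c_1$ and $t_v$ are integral, so the local maps match $c_0H_0(\CO_v)$ with $c_1H_1(\CO_v)$. We obtain a bijection
$$
\iota:X_0^+/U_0\longrightarrow X_1^+/U_1 .
$$
It preserves measure, commutes with $C(F)A_G$, and does not change the $\Sigma$-component of $\delta_c$. It remains to match the two truncation conditions.

\smallskip
\emph{The parabolic subgroups.} The equation $\delta_i\theta(\bP)\delta_i^{-1}=\bP$ says that $P=c_i(j)\bP(j)c_i(j)^{-1}$ does not depend on $j$. The sequence $\bP(j)$ is periodic exactly when $\gamma\in P$. In that case $P$ contains $D$, and hence every $\omega_\sigma$. So by \eqref{points}, $\bP$ is defined over $F$ exactly when $P$ is. Thus, for both values of $i$, the subgroups in the definition of $h_{\delta_i}$ correspond to the proper parabolic $F$-subgroups $P$ of $G$ containing $\gamma$. Call them $\bP^{(i)}$. The number $m_{\bP^{(i)}}$ does not depend on $i$.

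\smallskip
\emph{The degrees.} Let $e_P\in\bigwedge\fg$ span the top exterior power of the Lie algebra of the unipotent radical of $P$. Let $\chi\in X^*(D)_F$ be the character by which $D$ acts on $e_P$. Put
$$
d_P(c)=-\sum_v\sum_{j=0}^{\ell-1}\log\|c_v(j)^{-1}e_P\|_v .
$$
Then $\deg_{\bP^{(0)}}(y)=d_P(c_0y)$. The isometry statement in Lemma \ref{local}(2) gives
$$
d_P(\iota c)=d_P(c)+\ell\sum_v\log|\chi(t_v)|_v .
$$
For $\bP^{(1)}$, write $\mathbf e(j)=a_j\,c_1(j)^{-1}e_P$ with $a_j\in\bar F^\times$. The periodicity and rationality of $\mathbf e$ mean that
$$
a_{j+\ell}=\chi(\gamma)a_j,\qquad\sigma(a_j)=\chi(\omega_\sigma)^{-1}a_{j+k_\sigma}.
$$
So the product $a=a_0\cdots a_{\ell-1}$ satisfies
\begin{equation}\label{achi}
\sigma(a)/a=\chi(\gamma^{k_\sigma}\omega_\sigma^{-\ell}),
\end{equation}
and $\deg_{\bP^{(1)}}(y)=d_P(c_1y)-\sum_v\log|a|_v$.

Now $\gamma^{k_\sigma}\omega_\sigma^{-\ell}$ is a $1$-cocycle in $D$. For every $\chi\in X^*(D)_F$, equation \eqref{achi} therefore has a solution $a_\chi$, unique up to $F^\times$. By the product formula,
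$$
\lambda(\chi)=\sum_v\big(\ell\log|\chi(t_v)|_v-\log|a_\chi|_v\big)
$$
is a well-defined homomorphism $X^*(D)_F\to\BR$. We have shown that $\iota$ changes the degree attached to $P$ by $\lambda(\chi)$.

We are free to multiply $(t_v)$ by an element of $D(\BA)$. Every homomorphism $X^*(D)_F\to\BR$ has the form $\chi\mapsto\log|\chi(t)|_\BA$ with $t\in D(\BA)$. So we may arrange that $\lambda=0$. Then $\iota$ matches the integrands in \eqref{unfold}.
\end{proof}

\section{Proofs of the Functorial Transfers}

\subsection{Weak containment at fixed level}
Recall that a unitary representation $\mu$ is weakly contained in a family $(I_x)$ if $\|\mu(\phi)\|\le\sup_x\|I_x(\phi)\|$ for all test functions $\phi$.

\begin{lem}\label{closed}
Let $H$ be a connected reductive $F$-group and $U\subset H(\BA^\Sigma)$ a compact open subgroup. Let $\mu$ be an irreducible unitary representation of $H(\BA_\Sigma)$ that is weakly contained in $L^2([H])^U$. Then $\mu$ is the $\Sigma$-component of a summand of some $\Ind_{P(\BA)}^{H(\BA)}\varrho$, with $\varrho$ unitary and discrete. If $\mu$ is weakly contained in $L^2_{\rm cont}([H])^U$, one can take $P\neq H$.
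\end{lem}

\begin{proof}
Let $\mathcal X$ be the set of pairs $x=(P,\lambda)$, with $P=MN_P$ standard and $\lambda\in\sqrt{-1}\,(\fa_P^H)^*$. Let $I_x$ be the space of $U$-fixed vectors in the representation induced from $L^2_{\rm disc}([M])\otimes e^\lambda$. By \cite{L76}, $\mu$ is weakly contained in $(I_x)_{x\in\mathcal X}$. In the second case we may omit $P=H$.

Test functions act on $L^2_{\rm disc}([M])$ by compact operators (\cite{Mu}). In the compact picture, it follows that $I_x(\phi)$ is compact. This operator is norm continuous in $\lambda$. Integration by parts along $A_M$ shows that it tends to $0$ as $\lambda\to\infty$.

The kernel of $\mu$ in the group $C^*$-algebra is a prime ideal. So if $\mu$ is weakly contained in a finite union of families, it is weakly contained in one of them. Choose $\phi$ with $\mu(\phi)\neq0$. Then $\mu$ is weakly contained in the family indexed by the compact set $\{x:\|I_x(\phi)\|\ge\|\mu(\phi)\|/2\}$. By repeated subdivision and norm continuity, $\mu$ is weakly contained in a single $I_x$. Since $I_x$ is a representation by compact operators, $\mu$ is a direct summand of it (\cite[\S\S4.1, 5.4]{D}).
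\end{proof}

\subsection{Proof of Theorem \ref{BCthm}}
A Levi subgroup $M$ of $G$ satisfies (H), because $H^1(L,M)\to H^1(L,G)$ has trivial kernel. The integer $N$ was chosen to serve for $M$ as well. So we may argue by induction on the dimension among the Levi subgroups of $G$, keeping $n$ and $\nu$ fixed.

Suppose first that $\pi_\Sigma$ is the $\Sigma$-component of a summand of $\Ind_{P(\BA)}^{G(\BA)}\varrho$, with $P\neq G$ and $\varrho$ unitary and discrete. By induction, $\varrho$ has a transfer $\varrho'\in\Spec(M_K)$. A suitable summand of the representation induced from $\varrho'$ is then the required $\Pi$.

We may now exclude this case, so that $\pi$ is discrete. For $\chi\in X^*(G)_F$ and purely imaginary $s$, the characters $|\chi|_\BA^s$ and $|\chi|_{\BA_K}^s$ agree at the split places. After a twist we may therefore assume that $\pi\subset L^2([G])$. In \S\ref{ss:local}, choose $S$ so large and the groups $U_v$ so small that $\pi$ has nonzero vectors fixed by $U=\prod_{v\notin\Sigma}U_v$. Choose a compact open subgroup $U'\subset H_1(\BA^\Sigma)$ under which $1_{\Omega_1}$ is bi-invariant.

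Put $\mathcal G=G(\BA_\Sigma)$. Let $R_G$ and $R_{\rm cont}$ be its representations on $L^2([G])^U$ and $L^2_{\rm cont}([G])^U$. Let $R_K$ be the representation of $\mathcal G^\ell$ on $L^2([H_1])^{U'}$. By Lemma \ref{closed}, $\pi_\Sigma$ is not weakly contained in $R_{\rm cont}$. By the same lemma, it suffices to show that $\pi_\Sigma^{\boxtimes\ell}$ is weakly contained in $R_K$. Assume that it is not.

\smallskip
\emph{The test function.} The group $\mathcal G$ is of type I (\cite[Appendix]{C}). So the unitary dual of $\mathcal G^\ell$ is homeomorphic to $\widehat{\mathcal G}^{\,\ell}$ (\cite[Appendix B]{RW}). Hence $\pi_\Sigma$ has an open neighbourhood $O$ that misses the support of $R_{\rm cont}$, and such that $O^\ell$ misses the support of $R_K$.

In the ideal of $C^*(\mathcal G)$ corresponding to $O$, choose a positive element $b$ with $\pi_\Sigma(b)\neq0$. Then $R_G(b)\neq0$, while $R_{\rm cont}(b)=0$ and $R_K(b^{\otimes\ell})=0$. Approximate $b^{1/2}$ by a test function and rescale. We obtain $f=f_1^**f_1\in C_c^\infty(\mathcal G)$ with
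\begin{equation}\label{choice}
\|R_G(f)\|=1,\qquad\|R_{\rm cont}(f)\|<1,\qquad\|R_K(f^{\otimes\ell})\|<1 .
\end{equation}
The operator $R_G(f)$ is positive, and it is compact on the discrete spectrum. So $1$ is an isolated eigenvalue, whose eigenspace $V$ is nonzero and finite-dimensional. Let $e_V$ be the orthogonal projection onto $V$.

For $q\ge3$ put $\Phi_q=(f^{*q})^{\otimes\ell}$. By subadditivity, $|g|=O(q)$ on the support of $\Phi_q$. So Proposition \ref{identity} applies with $T=C_2q$, for a fixed $C_2$. Let $\Theta$ be the unitary operator $(\Theta\varphi)(y)=\varphi(\theta^{-1}y)$ on $L^2([H_i])$. It commutes with $1_T$. If $\psi$ is a fixed self-adjoint test function and $B$ is a bounded operator, then \eqref{HS} gives
\begin{equation}\label{trbound}
\big|\tr\big(1_TR(\psi)\,B\,R(\psi)\,\Theta\,1_T\big)\big|\le C_\psi(1+T)^{C_1}\|B\| .
\end{equation}
In both cases below, $1_TR(\Phi_q\otimes1_{\Omega_i})\Theta1_T$ has this form. It is therefore of trace class, and its trace is the integral $J_i^T(\Phi_q)$ of its kernel over the diagonal.

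\smallskip
\emph{The trace over $K$.} Take $\psi=f^{\otimes\ell}\otimes\mathrm{vol}(U')^{-1}1_{U'}$ and $B=R(\Phi_{q-2}\otimes1_{\Omega_1})$. Then
$$
\|B\|\le\mathrm{vol}(\Omega_1)\,\|R_K(f^{\otimes\ell})\|^{q-2}.
$$
By \eqref{choice} and \eqref{trbound}, $J_1^{C_2q}(\Phi_q)\to0$ as $q\to\infty$.

\smallskip
\emph{The trace over $F^\ell$.} Here $L^2([H_0])=L^2([G])^{\otimes\ell}$, and $\Theta$ permutes the factors cyclically. Take $\psi=f^{\otimes\ell}\otimes1_{U_0}$. Then $R(\psi)=e_V^{\otimes\ell}+B_0$, where $\|B_0\|<1$ and the two summands annihilate each other. Thus
$$
R(\Phi_q\otimes1_{\Omega_0})=e_V^{\otimes\ell}+R(\psi)\,B_0^{\,q-2}\,R(\psi).
$$
By \eqref{trbound}, the contribution of the second term tends to $0$. Since $1_T$ tends strongly to the identity,
$$
J_0^{C_2q}(\Phi_q)\longrightarrow\tr(e_V^{\otimes\ell}\Theta)=\dim V>0 .
$$
The two limits contradict Proposition \ref{identity}. This proves Theorem \ref{BCthm}.\qed

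\subsection{Proof of Theorem \ref{JLthm}}
Let $S_G$ be the set of places where $G$ is not quasi-split. It is a finite set of finite places, disjoint from $\Sigma_0$. Let $Z$ be the center of the simply connected cover of $G^*_{\rm ad}$. Put $X=X^*(Z)$ and $d=|X|\cdot|\Aut X|$.

By the Grunwald--Wang theorem (\cite[Chapter X]{AT}), there is a character $\xi:\Gamma\to\BQ/\BZ$ of order dividing $2nd$ which is trivial at $\Sigma_0$ and at the archimedean places, and unramified of order $nd$ at each place of $S_G$. Let $K$ be the field cut out by $n\xi$. Its degree $\ell$ divides $2d$. Multiplication by $n\ell$ identifies $\frac1{n\ell}\BZ/\BZ$ with $\BZ/n\ell\BZ$, and turns $\xi$ into a root of $K/F$. The field $K'$ cut out by $\xi$ satisfies (1).

We prove (2). The class of $G$ in $H^1(F,G^*_{\rm ad})$ is trivial at all places outside $S_G$. Let $v\in S_G$ and $w\mid v$, so that $K_w/F_v$ is cyclic of degree $d$. By local duality, the restriction map $H^2(F_v,Z)\to H^2(K_w,Z)$ is dual to the norm map
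$$
X^{\Gal(\bar F_v/K_w)}\longrightarrow X^{\Gamma_v}.
$$
The group $\Gal(K_w/F_v)$ acts on the source through a quotient of order dividing $|\Aut X|$. So the norm is $|X|$ times a homomorphism, and it vanishes.

By Kneser's theorem, the map $H^1(K_w,G^*_{\rm ad})\to H^2(K_w,Z)$ has trivial kernel (\cite[Theorem 6.4]{PR}). Thus the class of $G_K$ is everywhere locally trivial. It is trivial by the Hasse principle for adjoint groups. This gives (2), and (3) follows from Theorem \ref{BCthm}.\qed

\subsection{Proof of Corollary \ref{solv}}
Transfers of the stated kind can be composed, so we may assume that $L/F$ is cyclic. Let $\eta:\Gamma\to\BQ/\BZ$ cut out $L$. The obstruction to dividing $\eta$ by $2n$ lies in $H^2(F,\BZ/2n\BZ)$, and it vanishes at the real places.

The field $F^{\rm cyc}(\sqrt{-1})$ has cohomological dimension at most one (\cite[II.3.3]{Se}). So a class in $H^2(F^{\rm cyc},\BZ/2n\BZ)$ that vanishes over all real closures is zero (\cite[\S3]{Sc}). Hence $\eta=2n\xi$ on $\Gal(\bar F/F_1)$, for some finite layer $F_1$ and some character $\xi$. The character $2\xi$ is trivial on complex conjugations, and gives a root of $LF_1/F_1$.

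The extension $F_1/F$ has a root as well, given by a finite quotient of $\Gal(F^{\rm cyc}/F)\cong\hat\BZ$. Now apply Theorem \ref{BCthm} twice.\qed

\section{Explicit Cases and Limits of the Method}

Let $G$ be a simply connected or adjoint group of type $E_7$ that is split at the real places. Here $d=2$. By Theorem \ref{JLthm}, all cuspidal and residual representations of $G$ transfer to the split group $E_7$ over one cyclic extension of degree at most $4$. The same bound holds for quaternionic forms of $\mathrm{Sp}_{2m}$ and $\mathrm{GSp}_{2m}$, and for the odd orthogonal groups of \cite{JLXZ}, when they are split at the real places. If $\pi_v$ is supercuspidal for some $v\in\Sigma$, then $\Pi$ is cuspidal.

More generally, let $G$ be absolutely almost simple, simply connected or adjoint, and split at the real places. The last condition is empty when $F$ is totally imaginary. The Galois action on the Dynkin diagram factors through a subgroup of $S_3$, which is solvable. Applying Corollary \ref{solv} and then Theorem \ref{JLthm}, we obtain a potential transfer of $\Spec(G)$ to the Chevalley group of the same type.

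Our method cannot remove the condition at the real places. A character that is nontrivial on a complex conjugation is not divisible by $2$, so the corresponding extension has no root.

Some weakening of base change is also unavoidable within the $L^2$-spectrum. Let $\pi$ be the Saito--Kurokawa lift to $\SO_5$ of the representation $\tau$ generated by a holomorphic cusp form of level one, and let $K$ be imaginary quadratic. Every local component of $\tau_K$ is a principal series, and $\varepsilon(\frac12,\tau_K)=-1$. Arthur's multiplicity formula (\cite{A13}) then shows that no member of $\Spec(\SO_{5,K})$ is a base change of $\pi$ at almost all places. The exact base change in this example is a constituent of a non-unitary Eisenstein series, and our argument does not detect such representations.

\end{document}
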